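\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mat}{\mathrm M}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Nuc}{\mathrm{Nuc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}

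\title[Classification without nuclearity]{The classification of simple monotracial C*-algebras which are nuclear on the trace kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A class of simple separable exact C*-algebras, defined by axioms which do not include nuclearity, is shown to be classified by the Elliott invariant together with the $\mathrm{II}_1$ factor generated in the tracial representation. The class contains the classifiable nuclear algebras with a unique trace which is bounded, and also the reduced C*-algebras of free groups and many other reduced free products. In particular, every automorphism of $L(\F_n)$ is, up to an inner automorphism, the extension of an automorphism of $\mathrm C^*_r(\F_n)$.
\end{abstract}

\maketitle

\section{Introduction}

Simple separable C*-algebras with finite nuclear dimension which satisfy the UCT are determined by K-theory and traces (see \cite{CGSTW} for the history of the unital case, and \cite{EGLN} for the KK-contractible case). If such an algebra $A$ is infinite dimensional and has a unique tracial state $\tau$, then the factor $M_A=\pi_\tau(A)''$ is hyperfinite, so it does not appear in the invariant. Without nuclearity, $M_A$ is a further invariant, and one may ask when it is the only one. Some hypothesis is needed, as the non-nuclear subalgebras of UHF algebras in \cite{Da} show.

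We give an axiomatic answer, in which nuclearity is required only on pieces of small trace:
\begin{itemize}
\item[(N)] For every finite set $\cF\subseteq A$ and $\ep>0$ there is $\dt>0$ such that, for every contraction $c\in A$ with $\tau(c^*c)<\dt$, the map $x\mapsto c^*xc$ is within $\ep$ on $\cF$ of a nuclear completely positive contraction $A\to A$.
\end{itemize}
Denote by $\cN$ the class of infinite-dimensional simple separable exact C*-algebras which have a unique tracial state, strict comparison with respect to it, and property (N). We obtain the following theorem.

\begin{Theorem}[Theorem \ref{main}]
Let $A,B\in\cN$ satisfy the UCT, and be both unital or both non-unital. Then $A\cong B$ if and only if $M_A\cong M_B$ and $\mathrm{Ell}(A)\cong\mathrm{Ell}(B)$. Moreover, given isomorphisms $\theta\colon M_B\to M_A$ and $\alpha\colon\mathrm{Ell}(B)\to\mathrm{Ell}(A)$, there is a unitary $w\in M_A$ such that $\Ad w\circ\theta$ maps $B$ onto $A$ and induces $\alpha$.
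\end{Theorem}

Here $\mathrm{Ell}(A)$ consists of $\K_0(A)$, $\K_1(A)$, the map $\tau\colon\K_0(A)\to\mathbb R$, and the class of the unit if there is one.

For nuclear algebras (N) is automatic, and the theorem recovers the known classification in the case of a unique trace which is bounded. This includes the characterization of the Razak--Jacelon algebra $\mathcal W$ by Elliott, Gong, Lin, and Niu \cite{EGLN}. However, (N) holds much more widely. We prove it for all finite reduced free products of unital separable nuclear UCT algebras with respect to faithful tracial states (Theorem \ref{freeprod}). It also passes to matrix algebras and to ranges of conditional expectations, and so to algebras which come with no free product decomposition. One consequence is the following.

\begin{Corollary}[Corollary \ref{corFn}]
Let $2\le n<\infty$. The algebra $\mathrm C^*_r(\F_n)$ is the only unital UCT algebra $A\in\cN$ with $M_A\cong L(\F_n)$ and $(\K_0(A),[1],\K_1(A))\cong(\Z,1,\Z^n)$. The natural homomorphism
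\[
\mathrm{Aut}(\mathrm C^*_r(\F_n))\longrightarrow\mathrm{Out}(L(\F_n))\times\mathrm{GL}_n(\Z)
\]
is surjective.
\end{Corollary}

The closest earlier results concern algebras which are given as free products. Hirshberg and Phillips \cite{HP} found isomorphisms between infinite reduced free products. Elliott, Li, and Niu \cite{ELN} obtained classification theorems for reduced free products of nuclear algebras, and Corollary \ref{corfp}(1) overlaps with their work. Nawata \cite{Na} obtained isomorphisms after tensoring with $\mathcal W$. Uniqueness theorems for maps with a nuclear domain and a non-nuclear codomain are proved in \cite{HW}. In the theorem above, no decomposition is assumed, neither algebra need be nuclear, and the isomorphism of the factors is prescribed.

We follow Schafhauser's method of lifting along the trace-kernel extension (\cite{S1}, \cite{S2}; see also \cite{CGSTW} and \cite{S3}). In that method the map to be lifted is nuclear. Here it is not, and the first new step is to show that it nevertheless has a completely positive lift which acts nuclearly on the kernel (Proposition \ref{cplift}). The second is the proof of (N) for free groups (Theorem \ref{freegp}). It combines strong convergence of random unitaries with concentration of measure, as does Hayes's approach to the Peterson--Thom conjecture \cite{Ha}. We do not know whether (N) holds for the reduced C*-algebras of all hyperbolic groups.

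\section{The class $\cN$ and nuclearity on small corners}

We write c.p.c.\ for completely positive contractive, and u.c.p.\ for unital completely positive. A tracial von Neumann algebra $(M,\tau)$ has a faithful normal tracial state, and $\|x\|_2=\tau(x^*x)^{1/2}$. Property (N) makes sense for any C*-algebra $A$ with a faithful tracial state $\tau$, and we regard $A$ as a subalgebra of $M_A$. Strict comparison means that $\mathrm d_\tau(a)<\mathrm d_\tau(b)$ implies $a\precsim b$, for positive elements $a,b$ of matrix algebras over $A$.

We refer to \cite{BO} for nuclear maps and exactness. In particular, we use that exact C*-algebras are locally reflexive. Denote by $\Nuc(B,M)$ the set of nuclear c.p.c.\ maps $B\to M$. If $B\subseteq\mathrm B(H)$ is exact and $M$ is a von Neumann algebra, then
\begin{equation}\label{nuc}
\Nuc(B,M)=\{\Phi|_B:\ \Phi\colon\mathrm B(H)\to M\text{ is c.p.c.}\}.
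\end{equation}
Indeed, the right side is contained in the left because the inclusion $B\to\mathrm B(H)$ is nuclear. The reverse inclusion follows from Arveson's extension theorem and compactness. Thus $\Nuc(B,M)$ is convex and point-weak* compact.

\begin{defn}
Let $B$ be exact, let $\cF\subseteq B$ be finite, and let $(M,\tau)$ be a tracial von Neumann algebra. A function $f\colon\cF\to M$ will be said to be \emph{$(\dt,\ep)$-nuclear} if for every projection $p\in M$ with $\tau(p)<\dt$ there is $\Phi\in\Nuc(B,M)$ with
\[
\|p(f(x)-\Phi(x))p\|\le\ep,\qquad x\in\cF.
\]
An inclusion $B\subseteq M$ will be said to be \emph{nuclear on small corners} if for all $\cF$ and $\ep>0$ there is $\dt>0$ such that the inclusion $\cF\to M$ is $(\dt,\ep)$-nuclear.
\end{defn}

\begin{lem}\label{basic}
\begin{enumerate}
\item The set of $(\dt,\ep)$-nuclear functions $\cF\to M$ is weak* closed. If it contains $f_1,\dots,f_m$, and $c_j\in M$ satisfy $\sum c_j^*c_j\le1$, then it contains $\sum c_j^*f_j(\cdot)c_j$.
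\item Let $f$ be $(\dt,\ep)$-nuclear, with $\cF$ and $f(\cF)$ consisting of contractions. If $c\in M$ is a contraction and $\|c\|_2<\ep\sqrt\dt$, then $c^*f(\cdot)c$ is within $5\ep$ on $\cF$ of an element of $\Nuc(B,M)$.
\item If $B\subseteq M$ is nuclear on small corners, then so is $\Mat_k(B)\subseteq\Mat_k(M)$. So is $B_0\subseteq M_0$, for any C*-subalgebra $B_0\subseteq B$ and any von Neumann subalgebra $M_0\subseteq M$ containing $B_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Closedness follows from compactness of $\Nuc(B,M)$. Given $p$, the left support of $c_jp$ has trace at most $\tau(p)$. Choose $\Phi_j$ for $f_j$ and this projection, and use $\sum c_j^*\Phi_j(\cdot)c_j$.

(2) The projection $p=\chi_{(\ep,1]}(|c^*|)$ satisfies $\tau(p)<\dt$ and $\|c-pc\|\le\ep$. Choose $\Phi$ for $p$, and use $c^*\Phi(\cdot)c$.

(3) Let $p\in\Mat_k(M)$ be a projection of normalized trace $t$, and let $p'\in M$ be the supremum of the left supports of its rows. Then $p\le p'\otimes1_k$ and $\tau(p')\le k^2t$, so one can work entry by entry. For the second assertion, compose with the trace preserving conditional expectation onto $M_0$.
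\end{proof}

A \emph{weak expectation} for $A\subseteq M_A$ is a c.p.c.\ map $M_A\to A^{**}$ which is the identity on $A$.

\begin{lem}\label{pull}
Suppose that $A\subseteq M_A$ has a weak expectation. Let $B$ be exact, let $\cF\subseteq B$ be a finite set of contractions, and let $\ep>0$. There is a c.p.c.\ map $\alpha\colon B\to\Mat_k$ with the following property. Whenever $f\colon\cF\to M_A$ is $(\dt,\ep)$-nuclear with values in the unit ball of $A$, and $c\in A$ is a contraction with $\|c\|_2<\ep\sqrt\dt$, there is a c.p.c.\ map $\beta\colon\Mat_k\to A$ with
\[
\|c^*f(x)c-\beta\alpha(x)\|<6\ep,\qquad x\in\cF.
\]
\end{lem}

\begin{proof}
By exactness, choose c.p.c.\ maps $\alpha\colon B\to\Mat_k$ and $\beta_0\colon\Mat_k\to\mathrm B(H)$ with $\|\beta_0\alpha(x)-x\|<\ep$ on $\cF$. By Lemma \ref{basic}(2) and \eqref{nuc}, there is a map $\beta$ as required, but with values in $M_A$. Composing with the weak expectation, we obtain one with values in $A^{**}$. The c.p.c.\ maps $\Mat_k\to A$ form a convex set which is point-weak* dense in the c.p.c.\ maps $\Mat_k\to A^{**}$. By the Hahn--Banach theorem, the distance from a point of $A^{\cF}$ to a convex subset of $A^{\cF}$ equals its distance to the weak* closure of that subset in the bidual. The assertion follows.
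\end{proof}

\begin{prop}\label{equiv}
Let $A$ be exact, with a faithful tracial state $\tau$. Then $A$ has (N) if and only if the inclusion $A\subseteq M_A$ is nuclear on small corners and has a weak expectation. Property (N) passes to $\Mat_k(A)$, and to the range of any conditional expectation on $A$, with the restricted (and renormalized) trace.
\end{prop}

\begin{proof}
The two conditions imply (N) by Lemma \ref{pull}.

Assume (N), and choose $\dt$ for $\cF$ and $\ep$. A projection $p\in M_A$ with $\tau(p)<\dt$ is a strong* limit of contractions $c\in A$ with $\tau(c^*c)<\dt$. A point-weak* cluster point of the corresponding nuclear maps lies in $\Nuc(A,M_A)$ and is within $\ep$ of $x\mapsto pxp$ on $\cF$. So the inclusion is nuclear on small corners.

Let $z_A\in A^{**}$ be the central support of $\tau$, and let
\begin{equation}\label{rho}
\rho\colon M_A\to z_AA^{**}
\end{equation}
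be the inverse of the normal extension of $\pi_\tau$. Choose contractions $c_i\in A$ converging strong* to $1-z_A$. Then $\tau(c_i^*c_i)\to0$. By (N), Arveson's theorem, and compactness, there is a c.p.c.\ map $\Phi\colon M_A\to A^{**}$ with $\Phi(x)=(1-z_A)x$ for $x\in A$. Then $\rho+(1-z_A)\Phi$ is a weak expectation.

Both conditions pass to matrix algebras. For the last assertion, compose the maps in (N) with the conditional expectation.
\end{proof}

\section{Admissible lifts}\label{lifts}

In this section and the next, $A\in\cN$, and $M=M_A$, which is a $\mathrm{II}_1$ factor. We fix a separable exact C*-subalgebra $B\subseteq M$ which satisfies the UCT and is nuclear on small corners. The symbol $1$ denotes the unit of $M$.

Let $A_\infty=\ell^\infty(A)/c_0(A)$, and let $\iota\colon A\to A_\infty$ be the constant embedding. Let $P=P_A\subseteq A_\infty$ be the C*-algebra of sequences which converge in $\|\cdot\|_2$ to an element of $M$. By the Kaplansky density theorem, taking the limit gives an extension
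\begin{equation}\label{tk}
0\longrightarrow J\longrightarrow P\overset{q}{\longrightarrow}M\longrightarrow0 .
\end{equation}
The \emph{trace kernel} $J=J_A$ is also an ideal of $A_\infty$.

\begin{defn}
A \emph{lift} is a c.p.c.\ map $\phi\colon B\to P$ with $q\phi(x)=x$ for all $x\in B$. Let $(\phi_n(x))_n$ represent $\phi(x)$. The lift will be said to be \emph{admissible} if for every finite $\cF\subseteq B$ and $\ep>0$ there is $\dt>0$ such that $\phi_n|_{\cF}$ is $(\dt,\ep)$-nuclear for all large $n$. This does not depend on the representatives.
\end{defn}

\begin{prop}\label{cplift}
There is an admissible lift.
\end{prop}

\begin{proof}
Fix a finite set $\cF\subseteq B$ of contractions and $\eta>0$. Let $\mathcal C$ be the convex hull of the maps $B\to M$ of the form
\begin{equation}\label{form}
x\longmapsto h^{1/2}xh^{1/2}+(1-h)^{1/2}\Phi(x)(1-h)^{1/2},
\end{equation}
where $\Phi\in\Nuc(B,M)$, $h\in M$, $0\le h\le1$, and $\tau(1-h)<\eta$. Every $\psi\in\mathcal C$ is c.p.c., and $\|\psi(x)-x\|_2\le3\sqrt\eta$ for $x\in\cF$. We claim that some $\psi\in\mathcal C$ satisfies
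\begin{equation}\label{nearA}
\mathrm{dist}(\psi(x),A)<\eta,\qquad x\in\cF .
\end{equation}

We work in $M^{**}\supseteq A^{**}$. Let $z\in M^{**}$ be the central projection for which $(1-z)M^{**}$ is the kernel of the canonical normal map $M^{**}\to M$. With $\rho$ as in \eqref{rho}, this map sends both $x$ and $\rho(x)$ to $x$. Hence
\begin{equation}\label{split}
\rho(x)=zx+(1-z)\rho(x),\qquad x\in M.
\end{equation}
Choose positive contractions $h_i\in M$ converging strongly to $z$ in $M^{**}$. Then $\tau(1-h_i)\to0$. For $a\in A$, the elements $(1-h_i)a(1-h_i)$ converge weak* to $(1-z)a$. Since $A\subseteq M$ is nuclear on small corners, Lemma \ref{basic}(2) shows that the map $a\mapsto(1-z)a$ is a point-weak* limit, in $M^{**}$, of elements of $\Nuc(A,M)$.

Let $\mathcal T\subseteq(M^{**})^{\cF}$ be the weak* closure of $\{\Phi|_{\cF}:\Phi\in\Nuc(B,M)\}$, and let $S\subseteq M$ be the operator system spanned by $1$, $\cF$, and $\cF^*$. Since $A$ is locally reflexive, there are c.p.c.\ maps $\gamma_j\colon S\to A$ converging point-weak* to $\rho|_S$. If $\Psi\in\Nuc(A,M)$, then by \eqref{nuc} and Arveson's theorem $\Psi\gamma_j$ agrees on $\cF$ with an element of $\Nuc(B,M)$. Therefore $(1-z)\gamma_j|_{\cF}\in\mathcal T$ for each $j$, and so $(1-z)\rho|_{\cF}\in\mathcal T$.

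In \eqref{form}, take $h=h_i$, pass to this limit in $\Phi$, and then pass to the limit in $i$. By \eqref{split}, $\rho|_{\cF}$ lies in the weak* closure of $\mathcal C|_{\cF}$. It also lies in $(A^{**})^{\cF}$, the weak* closure of $A^{\cF}$. So $0$ lies in the weak closure of the convex set $\mathcal C|_{\cF}-A^{\cF}\subseteq M^{\cF}$, and hence in its norm closure. This proves \eqref{nearA}.

Choose such a map $\psi_n$ for $\eta=1/n$ and $\cF=\cF_n$, where the $\cF_n$ increase and have dense union in the unit ball of $B$. Then $(\psi_n)$ defines a lift. By Lemma \ref{basic}(1), if the inclusion of a finite subset of $B$ in $M$ is $(\dt,\ep)$-nuclear, then so is the restriction of every $\psi_n$ to that subset. Thus the lift is admissible.
\end{proof}

\begin{lem}\label{kernel}
\begin{enumerate}
\item If $\phi$ is an admissible lift and $c\in J$, then $c^*\phi(\cdot)c\colon B\to J$ is nuclear.
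\item If $a\in(P+\C1)_+$, $q(a)\ne0$, $b\in J_+$, and $\eta>0$, then $x^*ax=(b-2\eta)_+$ for some $x\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{pull} in each sufficiently late coordinate, with the same $\alpha$. This shows that the map is nuclear into $A_\infty$. Then compress by an approximate unit of $J$.

(2) Choose positive representatives $(a_n)$ and $(b_n)$, a number $0<\ep<\|q(a)\|$, and a strictly positive $s\in A$. Put $a_n'=(a_n-\ep)_+^{1/2}s(a_n-\ep)_+^{1/2}\in A$. Then $\mathrm d_\tau(a'_n)=\mathrm d_\tau((a_n-\ep)_+)$ is eventually bounded away from $0$, while $\mathrm d_\tau((b_n-\eta)_+)\to0$. By strict comparison, for large $n$ there is $y_n\in A$ with $y_n^*y_n=(b_n-2\eta)_+$ and $y_ny_n^*\in\overline{a_n'Aa_n'}$. Put $x_n=g(a_n)y_n$, where $g(t)=\max(t,\ep)^{-1/2}$.
\end{proof}

A completely positive map $\sigma$ into a multiplier algebra $\cM(I)$ is \emph{weakly nuclear} if $c^*\sigma(\cdot)c$ is nuclear into $I$ for every $c\in I$. An extension with ideal $I$ and middle term $E$ is \emph{purely large} if, for every $c\in E\setminus I$, the algebra $\overline{cIc^*}$ contains a stable subalgebra which is full in $I$ \cite{EK}.

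\begin{lem}\label{adapted}
Suppose that $1\notin B$. Let a non-empty finite set of admissible lifts and a separable subset of $J$ be given. There is a separable C*-algebra $E\subseteq q^{-1}(B)$, containing this subset and the ranges of the lifts, such that
\begin{enumerate}
\item $I=E\cap J$ is stable and is an essential ideal of $E+\C1$, so that $E+\C1\subseteq\cM(I)$;
\item the extension $0\to I\to E+\C1\to B+\C1\to0$ is purely large;
\item the given lifts are weakly nuclear as maps into $\cM(I)$.
\end{enumerate}
Moreover, every lift $B\to E$ which is weakly nuclear into $\cM(I)$ is admissible.
\end{lem}

We shall say that such an algebra $E$ is \emph{adapted} to the given lifts.

\begin{proof}
Let $E_1$ be generated by the given data and a non-zero element of $J$. Given $E_k$, choose countable dense subsets of $E_k\cap J$, $(E_k\cap J)_+$, and $(E_k+\C1)_+$. Obtain $E_{k+1}$ by adjoining countably many elements of $J$, as follows. For each $c$ in the first set and each given lift, adjoin the ranges of maps from matrix algebras which witness Lemma \ref{kernel}(1). For $b$ in the second set, $a$ in the third, and rational $t,\eta>0$ with $q((a-t)_+)\neq0$, adjoin an element given by Lemma \ref{kernel}(2) for $(a-t)_+$, $b$, and $\eta$. Let $E$ be the closure of $\bigcup E_k$. Then (3) holds. Since $\|a-a'\|<t$ implies $(a'-t)_+\precsim a$, we also have, in $E+\C1$,
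\begin{equation}\label{dom}
b\precsim a\qquad\text{whenever } b\in I_+\text{ and } a\in(E+\C1)_+\setminus I .
\end{equation}
In particular $I$ is essential.

For $a$ as in \eqref{dom}, the algebra $D=\overline{aIa}$ is full in $I$. Let $b\in D_+$ and $\eta>0$. Choose a positive contraction $e\in\mathrm C^*(b)$ with $e(b-\eta)_+=(b-\eta)_+$, and apply \eqref{dom} to $a'=(1-e)a(1-e)$. We obtain $y\in D$ with $y^*y=(b-\eta)_+$ and $yy^*\in\overline{a'Ia'}$, so that $yy^*\perp y^*y$. By the Hjelmborg--R\o rdam criterion (Theorem 2.1 and Proposition 2.2 of \cite{HR}), $D$ is stable. This proves (2), and the case $a=1$ gives (1).

Finally, let $\psi\colon B\to E$ be a weakly nuclear lift, and let $\phi$ be one of the given lifts. Fix $\cF$ and $\ep$. Since $\psi-\phi$ has range in $I$, a quasicentral approximate unit provides positive contractions $e,e'\in I$ such that, to within $\ep$ on $\cF$,
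\[
\psi(x)\approx e^{1/2}\big(e'\psi(x)e'\big)e^{1/2}+(1-e)^{1/2}\phi(x)(1-e)^{1/2}.
\]
On $\cF$ the map $e'\psi(\cdot)e'$ is within $\ep$ of a composition $\beta\alpha$ of c.p.c.\ maps through a matrix algebra. Lift $\beta$ to c.p.c.\ maps $\beta_n$ into $A$. Each $\beta_n\alpha$ belongs to $\Nuc(B,M)$, so Lemma \ref{basic}(1) shows that $\psi$ is admissible.
\end{proof}

\section{A uniqueness theorem and an existence theorem}\label{KKsec}

Let $I$ be separable and stable. Two homomorphisms $\psi,\phi\colon B\to\cM(I)$ which agree modulo $I$ define a class $[\psi,\phi]\in\KK(B,I)$. It is unchanged if both maps are conjugated by a unitary of $\cM(I)$, or one of them by a unitary of $1+I$, and $[\psi,\phi]+[\phi,\chi]=[\psi,\chi]$. If both maps have range in an algebra $E$ containing $I$ as an ideal, then $[\psi,\phi]$ has image $[\psi]-[\phi]$ in $\KK(B,E)$. For non-separable $D$, the group $\KK(B,D)$ is the inductive limit over the separable subalgebras of $D$.

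Since $B$ satisfies the UCT, it is KK-equivalent to a commutative algebra. So $\KK(B,\cdot)$ has a six-term exact sequence for every extension, and agrees with Skandalis's nuclear KK-theory \cite{Sk}. We shall use the following known facts (see \cite{S1} and \cite{S2} for an account of the nuclear theory in this form).

\begin{itemize}
\item[(K1)] Every class in $\KK(B,I)$ is $[\alpha,\beta]$ for weakly nuclear homomorphisms $\alpha,\beta$.
\item[(K2)] Suppose that an extension of $B$ by $I$ has a weakly nuclear c.p.c.\ splitting and has class zero in $\KK^1(B,I)$. Then its sum with some weakly nuclear homomorphism $B\to\cM(I)$ splits by a weakly nuclear homomorphism. (This is the identification $\mathrm{Ext}_{\mathrm{nuc}}=\KK^1_{\mathrm{nuc}}$.)
\item[(K3)] Suppose that an extension of $B$ by $I$ becomes purely large when a new unit is adjoined. Then its sum with any weakly nuclear homomorphism $B\to\cM(I)$ is equivalent to the extension itself, by a unitary of $\cM(I)$. (This is Theorem 6 of \cite{EK}, applied to the unitization; see also \cite{Ga1}.)
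\item[(K4)] If $\psi,\phi$ are weakly nuclear and $[\psi,\phi]=0$, then there is a weakly nuclear homomorphism $\sigma\colon B\to\cM(I)$ such that $\phi\oplus\sigma$ and $\psi\oplus\sigma$ are approximately unitarily equivalent by unitaries in $1+\Mat_2(I)$ (Section 3 of \cite{DE}).
\end{itemize}

From now on we assume that either $1\notin B$, or $1\in A\cap B$. We call the latter \emph{the unital case}. An \emph{admissible homomorphism} is an admissible lift which is a homomorphism, required to be unital in the unital case.

The step from (K4) to the next theorem is a special case of Szab\'o's uniqueness theorem \cite{Sz}. We include a short proof of the approximate form which we need.

\begin{thm}\label{uniq}
If $\psi,\phi\colon B\to P$ are admissible homomorphisms and $[\psi,\phi]=0$ in $\KK(B,J)$, then $\psi$ and $\phi$ are approximately unitarily equivalent by unitaries in $1+J$.
\end{thm}

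\begin{proof}
Suppose first that $1\notin B$. Choose $E$ adapted to $\psi$ and $\phi$, so large that $[\psi,\phi]=0$ in $\KK(B,I)$. Let $\sigma$ be as in (K4). Choose isometries $s_n\in\cM(I)$ with $\sum s_ns_n^*=1$ strictly, and put $\sigma_\infty=\sum s_n\sigma(\cdot)s_n^*$. By (K3) there is an isometry $T\in\cM(I)$ with $\phi(x)T-T\sigma_\infty(x)\in I$ for all $x$. Since $\|bs_n\|\to0$ for $b\in I$, the isometries $t_n=Ts_n$ satisfy
\begin{equation}\label{tn}
\|bt_n\|\to0,\qquad\|\phi(x)t_n-t_n\sigma(x)\|\to0,\qquad\|\psi(x)t_n-t_n\sigma(x)\|\to0
\end{equation}
for $b\in I$ and $x\in B$.

Given $\cF$ and $\ep$, choose a unitary $u=1+y$, with $y\in\Mat_2(I)$, such that
\[
d(x)=u(\phi(x)\oplus\sigma(x))-(\psi(x)\oplus\sigma(x))u
\]
has norm less than $\ep$ on $\cF$. Let $R_n$ be the row $(1,\ t_n)$, and put $v_n=1+R_nyR_n^*\in1+I$. Then
\[
v_n^*v_n-1=R_ny^*\begin{pmatrix}0&t_n\\t_n^*&0\end{pmatrix}yR_n^*\longrightarrow0,
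\]
and similarly $v_nv_n^*\to1$. By \eqref{tn}, up to an error tending to $0$, the element $v_n\phi(x)-\psi(x)v_n$ equals
\[
\phi(x)-\psi(x)+R_n\big(y(\phi(x)\oplus\sigma(x))-(\psi(x)\oplus\sigma(x))y\big)R_n^*=R_nd(x)R_n^*.
\]
This has norm less than $2\ep$ on $\cF$. The unitary part of $v_n$, for large $n$, is as required.

In the unital case, apply the above to $B\oplus0\subseteq\Mat_2(M)$ and $\Mat_2(A)\in\cN$. (As in Lemma \ref{basic}(3), a lift $\phi$ is admissible exactly when $\phi\oplus0$ is.) The resulting unitaries almost commute with $1\oplus0$. Compress them by this projection and take unitary parts.
\end{proof}

\begin{thm}\label{exist}
\begin{enumerate}
\item Let $\phi$ be an admissible homomorphism and let $\lambda\in\KK(B,J)$, with $\lambda_*[1]=0$ in the unital case. There is an admissible homomorphism $\psi$ with $[\psi,\phi]=\lambda$.
\item Let $\kappa\in\KK(B,A)$ satisfy $\tau\circ\kappa_*=\tau$ on $\K_0(B)$, with $\kappa_*[1]=[1]$ in the unital case. There is an admissible homomorphism $\psi$ with $[\psi]=\iota_*\kappa$ in $\KK(B,P)$.
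\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $1\notin B$.

(1) Choose $E$ adapted to $\phi$, so large that $\lambda$ comes from a class $[\alpha,\beta]\in\KK(B,I)$ as in (K1). Let $\gamma$ be the infinite repeat of $\alpha\oplus\beta$. Both $\alpha\oplus\gamma$ and $\beta\oplus\gamma$ are unitarily equivalent to $\gamma$. Hence $[\alpha,\beta]=[\Ad v\circ\gamma,\gamma]$ for a unitary $v\in\cM(I)$ which commutes with $\gamma(B)$ modulo $I$. By (K3), a unitary conjugate $\phi'=u(\phi\oplus\gamma)u^*$ agrees with $\phi$ modulo $I$. Put $v'=u(1\oplus v)u^*$ and $\psi=\Ad v'\circ\phi$. Then $\psi$ is weakly nuclear and agrees with $\phi$ modulo $I$. So it has range in $E$, and it is admissible by Lemma \ref{adapted}. Finally,
\[
[\psi,\phi]=[\Ad v'\circ\phi,\Ad v'\circ\phi']+[\Ad v'\circ\phi',\phi']+[\phi',\phi]=[\Ad v'\circ\phi',\phi']=[\alpha,\beta].
\]

(2) Since $\K_0(M)=\mathbb R$ and $\K_1(M)=0$, the UCT gives $\KK(B,M)=\mathrm{Hom}(\K_0(B),\mathbb R)$. So the class of the inclusion $B\to M$ is $q_*\iota_*\kappa$, and it is annihilated by the boundary map of \eqref{tk}. By naturality, the extension $q^{-1}(B)$ has class zero in $\KK^1(B,J)$. Choose $E$ adapted to the lift of Proposition \ref{cplift}, so large that $E$ has class zero in $\KK^1(B,I)$. By (K2) and (K3), $E$ splits by a weakly nuclear homomorphism $\phi$, which is admissible by Lemma \ref{adapted}. The class $\iota_*\kappa-[\phi]\in\KK(B,P)$ vanishes in $\KK(B,M)$, so it comes from some $\lambda\in\KK(B,J)$. Now apply (1).

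In the unital case, the above gives, for either statement, a map $\psi\colon B\oplus0\to\Mat_2(P)$. The class $[\psi(1),1\oplus0]\in\K_0(J)$ is zero; for (2), use that $\K_0(J)\to\K_0(P)$ is injective, as $\K_1(M)=0$. Apply Theorem \ref{uniq} to the subalgebra $\C(1\oplus0)$. Since close projections are conjugate, we obtain a unitary in $1+\Mat_2(J)$ which conjugates $\psi(1)$ to $1\oplus0$. Conjugation by it changes neither the classes nor admissibility, and yields a unital map into $P$.
\end{proof}

\section{An isomorphism theorem}

To pass from $P$ to $A$ we use intertwining by reindexing, as in \cite{Ga2}. The unitaries of Theorem \ref{uniq} are close to $1$ in $\|\cdot\|_2$, and this allows us to keep track of the map into $M$.

\begin{thm}\label{embed}
Let $A$, $B$, and $\kappa$ be as in Theorem \ref{exist}(2). There is a unitary $w\in M$ such that $wBw^*\subseteq A$ and $\Ad w\colon B\to A$ induces $\kappa_*$ on K-theory.
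\end{thm}

\begin{proof}
Let $\phi$ be an admissible homomorphism with $[\phi]=\iota_*\kappa$. For a map $r\colon\N\to\N$ tending to infinity, define $r^*(a_n)_n=(a_{r(n)})_n$. This is an endomorphism of the extension \eqref{tk} which fixes $\iota(A)$ and induces the identity on $M$. The homomorphism $r^*\phi$ is admissible. Put
\[
c(r)=[r^*\phi,\phi]\in\KK(B,J).
\]
The image of $c(r)$ in $\KK(B,P)$ is $[r^*\phi]-[\phi]=0$. So $c(r)$ lies in the range of the boundary map from $\KK^1(B,M)$, on which every $s^*$ acts trivially. Hence
\[
c(r\circ s)=[s^*r^*\phi,s^*\phi]+[s^*\phi,\phi]=c(r)+c(s).
\]
Let $s_0(n)=2n$ and $s_1(n)=2n-1$. Given $r$, define $t$ by $t\circ s_0=\id$ and $t\circ s_1=r$. Then $c(r)=c(s_1)-c(s_0)$. This does not depend on $r$, so $c(r)=c(\id)=0$. By Theorem \ref{uniq}, any two of the maps $r^*\phi$ are approximately unitarily equivalent by unitaries in $1+J$.

Let $\cF_k\subseteq B$ be increasing finite sets with dense union. For each $k$ there is $n_k$ such that, for all $m,n\ge n_k$, some unitary $u\in1+A$ satisfies
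\[
\|u-1\|_2<2^{-k},\qquad\|u\phi_m(x)u^*-\phi_n(x)\|<2^{-k}\quad(x\in\cF_k).
\]
Otherwise a sequence of bad pairs $(m,n)$ would define two inequivalent reindexings of $\phi$. We may take $(n_k)$ increasing. Let $u_k$ be such a unitary for $(m,n)=(n_{k+1},n_k)$, and put $w_k=u_1\cdots u_{k-1}$. Then $(w_k)$ converges in $\|\cdot\|_2$ to a unitary $w\in M$. For $x\in\bigcup\cF_k$, the sequence $w_k\phi_{n_k}(x)w_k^*$ converges in norm in $A$, and in $\|\cdot\|_2$ to $wxw^*$. So $wBw^*\subseteq A$.

With $r(k)=n_k$, the maps $\iota\circ\Ad w$ and $r^*\phi$ are conjugate by the unitary $(w_k)\in1+A_\infty$. Since $\iota_*\colon\K_*(A)\to\K_*(A_\infty)$ is injective, $\Ad w$ induces $\kappa_*$.
\end{proof}

\begin{thm}\label{main}
Let $A,B\in\cN$ satisfy the UCT, and be both unital or both non-unital. Let $\theta\colon M_B\to M_A$ and $\alpha\colon\mathrm{Ell}(B)\to\mathrm{Ell}(A)$ be isomorphisms. Then there is a unitary $w\in M_A$ such that $\Ad w\circ\theta$ restricts to an isomorphism $B\to A$ which induces $\alpha$. In particular, $A\cong B$ if and only if $M_A\cong M_B$ and $\mathrm{Ell}(A)\cong\mathrm{Ell}(B)$.
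\end{thm}

\begin{proof}
Identify $M_B$ with $M=M_A$ by $\theta$, which preserves the trace. Both $A$ and $B$ are nuclear on small corners of $M$, by Proposition \ref{equiv}. By the UCT, $\alpha$ is induced by a class in $\KK(B,A)$. By Theorem \ref{embed}, after conjugating $B$ by a unitary of $M$, we may assume that $B\subseteq A$ and that the inclusion $i$ induces $\alpha$. By the UCT again, $i$ is a KK-equivalence. We now have $P_B\subseteq P_A$ and $J_B\subseteq J_A$. The constant embeddings $\iota_A$ and $\iota_B$ are admissible.

Apply Theorem \ref{exist}(2) to $[i]^{-1}$, with the roles of $A$ and $B$ exchanged, to obtain an admissible homomorphism $\psi\colon A\to P_B$. The restriction map $\KK(A,J_B)\to\KK(B,J_B)$ is bijective. So by Theorem \ref{exist}(1) we may arrange that
\[
[\psi|_B,\iota_B]=0\quad\text{in }\KK(B,J_B).
\]
The class $[\psi,\iota_A]\in\KK(A,J_A)$ then restricts to zero on $B$, and is therefore zero.

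Let $\cF\subseteq B$ and $\mathcal G\subseteq A$ be finite and let $\ep>0$. By Theorem \ref{uniq}, there is a unitary $u\in1+J_A$ with $uau^*\approx\psi(a)$ on $\cF\cup\mathcal G$, and a unitary $v\in1+J_B$ with $v\psi(b)v^*\approx b$ on $\cF$, to any desired accuracy. Note that $v\psi(A)v^*\subseteq B_\infty$. A late coordinate of $vu$ is therefore a unitary $U\in1+A$ with
\begin{equation}\label{one}
\|U-1\|_2<\ep,\qquad\|UbU^*-b\|<\ep\ \ (b\in\cF),\qquad\mathrm{dist}(UaU^*,B)<\ep\ \ (a\in\mathcal G).
\end{equation}

We finish with a one-sided Elliott intertwining (as in Proposition 2.3.5 of \cite{Ro}). Let $(a_j)$ and $(b_j)$ be dense sequences in $A$ and $B$. Using \eqref{one}, choose inductively unitaries $U_n\in1+A$ and elements $b_{j,n}\in B$, $j\le n$, such that, with $w_n=U_1^*\cdots U_n^*$,
\[
\|U_n-1\|_2<2^{-n},\qquad\|w_n^*a_jw_n-b_{j,n}\|<2^{-n}\quad(j\le n),
\]
and $U_n$ commutes to within $2^{-n}$ with $b_j$ for $j\le n$, and with $b_{j,m}$ for $j\le m<n$. Then $(w_n)$ converges in $\|\cdot\|_2$ to a unitary $w\in M$, and $w_nbw_n^*\to wbw^*$ in norm for $b\in B$. So $\Ad w$ maps $B$ into $A$ and induces $i_*=\alpha$. Moreover $\|wb_{j,n}w^*-a_j\|\le2^{1-n}$, so that $wBw^*=A$.

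Conversely, an isomorphism $B\to A$ preserves the unique tracial state, and so induces isomorphisms of both invariants.
\end{proof}

\begin{cor}
Two KK-contractible algebras in $\cN$ are isomorphic if and only if they generate isomorphic $\mathrm{II}_1$ factors.
\end{cor}

\begin{proof}
Such algebras satisfy the UCT, have zero K-theory, and are non-unital since they have a trace.
\end{proof}

\section{The case of free groups and free products}

Let $u_1,\dots,u_n$ be the canonical generators of $\mathrm C^*_r(\F_n)\subseteq L(\F_n)\subseteq\mathrm B(H)$, where $H=\ell^2(\F_n)$. Let $U_1,\dots,U_n$ be independent Haar distributed unitaries in $\Mat_N$. Their $*$-moments converge in probability to those of the $u_i$ (see \cite{VDN}). We need two further facts about them.

\begin{itemize}
\item[(R1)] For each $t>0$, the probability that
\[
\Big\|\re\sum U_i\otimes b_i\Big\|>(1+t)\Big\|\re\sum u_i\otimes b_i\Big\|
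\]
tends to $0$ as $N\to\infty$, uniformly over $k\le N$ and deterministic $b_1,\dots,b_n\in\Mat_k$. (See \cite{BC} or \cite{CGV}, where much larger $k$ are allowed.)
\item[(R2)] There is a constant $c_0>0$ such that, if $f\colon\mathrm U(N)^n\to\mathbb R$ is $L$-Lipschitz for the $\ell^2$-sum of the unnormalized Hilbert--Schmidt metrics, then $\mathbb P(f\ge\mathbb Ef+t)\le\exp(-c_0Nt^2/L^2)$ \cite{MM}.
\end{itemize}

\begin{lem}\label{flat}
For each $\eta>0$ there is $\dt>0$ such that, for every projection $p\in L(\F_n)$ with $0<\tau(p)<\dt$, there is a u.c.p.\ map $\Phi\colon\mathrm B(H)\to pL(\F_n)p$ with
\[
\|\Phi(u_i)-pu_ip\|_2\le\eta\|p\|_2,\qquad i=1,\dots,n.
\]
\end{lem}

\begin{proof}
We may assume that $\eta<1$. Put $t=\eta/6$. Let $\tr$ be the normalized trace of $\Mat_k$, and give $\Mat_k^n$ the norm $|b|=(\sum\tr(b_i^*b_i))^{1/2}$. Let $K_k\subseteq\Mat_k^n$ be the compact convex set of tuples $(\Phi(u_i))_i$, where $\Phi\colon\mathrm B(H)\to\Mat_k$ is u.c.p. For $b\in\Mat_k^n$ and $k\le N$, put
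\[
h(b)=\max_{y\in K_k}\re\sum\tr(b_iy_i),\qquad f_b(U)=\max_V\re\sum\tr(b_iV^*U_iV),
\]
where $V$ runs over the isometries $\C^k\to\C^N$. Both are $\sqrt n$-Lipschitz in $b$. If $|b|\le1$, then $f_b$ is $k^{-1/2}$-Lipschitz in $U$.

Fix $b$ with $|b|\le1$, and put $S=\re\sum u_i\otimes b_i^{\mathrm T}$. The formula $\omega(x\otimes y^{\mathrm T})=\tr(\Phi(x)y)$ identifies the u.c.p.\ maps $\Phi$ with the states $\omega$ of $\mathrm B(H)\otimes\Mat_k$ which extend $\tr$. So, by the Hahn--Banach theorem,
\[
h(b)=\inf\{\tr(c):c=c^*\in\Mat_k,\ S\le1\otimes c\}.
\]
The automorphism $u_i\mapsto-u_i$ shows that $S\le1\otimes c$ implies $-S\le1\otimes c$. Hence there is a positive invertible $c$ with $\tr(c)\le h(b)+t$ and $\|(1\otimes c^{-1/2})S(1\otimes c^{-1/2})\|\le1$. Apply (R1) to the coefficients $c^{-1/2}b_i^{\mathrm T}c^{-1/2}$. For $N$ large, independently of $k$ and $b$, with probability at least $1/2$ we have
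\[
\re\sum U_i\otimes b_i^{\mathrm T}\le\Big(1+\frac t{\sqrt n+t}\Big)\,1\otimes c,
\]
and so $f_b(U)\le h(b)+2t$. By (R2) applied to $-f_b$, it follows that $\mathbb Ef_b\le h(b)+3t$ for large $N$. By (R2) again,
\[
\mathbb P\big(f_b(U)>h(b)+4t\big)\le\exp(-c_0Nkt^2).
\]

The unit ball of $\Mat_k^n$ has a $(t/\sqrt n)$-net with at most $(3\sqrt n/t)^{2nk^2}$ elements. Choose $0<\dt<1$ with $2n\dt\log(3\sqrt n/t)\le c_0t^2/2$. Outside an event of probability at most $\sum_{k\ge1}\exp(-c_0Nkt^2/2)$, we have $f_b(U)\le h(b)+\eta$ for all $k\le\dt N$ and all $|b|\le1$. By separation, this says that
\begin{equation}\label{allV}
\mathrm{dist}\big((V^*U_iV)_i,K_k\big)\le\eta\quad\text{for all }k\le\dt N\text{ and all isometries }V\colon\C^k\to\C^N .
\end{equation}

Choose tuples $U^{(N)}$ which satisfy \eqref{allV} for large $N$ and whose $*$-moments converge. They embed $L(\F_n)$ in a tracial ultraproduct of the algebras $\Mat_N$. Represent $p$ by projections of rank at most $\dt N$. The u.c.p.\ maps given by \eqref{allV} define a u.c.p.\ map into the corner of the ultraproduct cut down by $p$, with the required estimate. Compose it with the trace preserving conditional expectation onto $L(\F_n)$.
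\end{proof}

\begin{lem}\label{gens}
Let $B\subseteq M$ be exact and generated by a set $\mathcal U\ni1$ of unitaries. Suppose that for each finite $\cF\subseteq\mathcal U$ and $\ep>0$ the inclusion $\cF\to M$ is $(\dt,\ep)$-nuclear for some $\dt>0$. Then $B\subseteq M$ is nuclear on small corners.
\end{lem}

\begin{proof}
We may assume that $1\in\cF=\cF^*$. Fix $\ell$. Given $p$, let $p'$ be the supremum of the projections $vpv^*$, over the products $v$ of $\ell$ elements of $\cF$. Then $\tau(p')\le|\cF|^\ell\tau(p)$. If this is less than $\dt$, there is a nuclear c.p.c.\ map $\Phi\colon B\to p'Mp'$ with $\|\Phi(u)-p'up'\|\le\ep$ for $u\in\cF$. Let $\Phi=V^*\pi(\cdot)V$ be a Stinespring dilation. If $\xi$ is a unit vector such that $\xi$ and $u\xi$ lie in the range of $p'$, then
\[
\|\pi(u)V\xi-Vu\xi\|^2\le2-2\re\langle\Phi(u)\xi,u\xi\rangle\le2\ep.
\]
Hence $\|(\Phi(v)-v)p\|\le\ell\sqrt{2\ep}+\ep$ for every such product $v$. As $\cF$ and $\ell$ vary, these products span a dense subspace of $B$.
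\end{proof}

\begin{thm}\label{freegp}
The inclusion $\mathrm C^*_r(\F_n)\subseteq L(\F_n)$ is nuclear on small corners.
\end{thm}

\begin{proof}
Write $M=L(\F_n)$. Fix $L\in\N$ and $\eta>0$, let $\dt$ be given by Lemma \ref{flat}, and let $0<\tau(p)<\dt$. We shall find a u.c.p.\ map $\Phi\colon\mathrm B(H)\to pMp$ with
\begin{equation}\label{goal}
\|\Phi(u_i)-pu_ip\|\le\ep:=Cn/L+3n2^L\eta,\qquad i=1,\dots,n,
\end{equation}
where $C$ is an absolute constant. Since $\ep$ can be made arbitrarily small, the theorem then follows from \eqref{nuc} and Lemma \ref{gens}. The tuples $(\Phi(u_i))_i$ form a weak* compact convex set. By the Hahn--Banach theorem it is enough, given $z_i\in pMp$ with $\sum\|z_i\|_1\le1$, to find $\Phi$ with $|\sum\tau(z_i(u_i-\Phi(u_i)))|\le\ep$.

Put $d=p+\sum(|z_i|+|z_i^*|)$. Then $\tau(d)\le3$, and $z_i=d^{1/2}y_id^{1/2}$ for contractions $y_i$. Let $e_j=\chi_{[2^j,2^{j+1})}(d)$, $j\ge0$. For $j>l$,
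\[
\|e_jz_ie_l\|_1\le\|e_jd^{1/2}\|_1\,\|d^{1/2}e_l\|\le\sqrt2\cdot2^{-(j-l)/2}\,\tau(de_j),
\]
and the same bound holds for $e_lz_ie_j$. Partition the integers into intervals of length $L$, with a uniformly random offset. The probability that $j$ and $l$ are separated is at most $|j-l|/L$. Let $Q_s$ be the sum of the $e_j$ over the $s$th interval. Since $\sum_{r\ge1}r2^{-r/2}<\infty$, for some offset we have
\[
\sum_i\Big\|z_i-\sum_sQ_sz_iQ_s\Big\|_1\le Cn/L.
\]
Let $\Phi_s$ be given by Lemma \ref{flat} for each non-zero $Q_s$, and put $\Phi=\sum\Phi_s$. Then
\[
\big|\tau\big(Q_sz_iQ_s(u_i-\Phi_s(u_i))\big)\big|\le\|dQ_s\|\,\eta\,\tau(Q_s)\le2^L\eta\,\tau(dQ_s).
\]
Summing over $s$ and $i$ gives the required estimate, and hence \eqref{goal}.
\end{proof}

\begin{thm}\label{freeprod}
Let $A_1,\dots,A_m$ be unital separable nuclear C*-algebras which satisfy the UCT, with faithful tracial states. Then their reduced free product $A$ is exact, satisfies the UCT, and has property (N).
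\end{thm}

\begin{proof}
Exactness is a theorem of Dykema (see \cite{BO}), and the UCT follows from \cite{FG}. By Theorem A of \cite{S2}, each $A_i$ embeds, preserving the trace, in a simple unital AF algebra with a unique trace. Taking a tensor product, we may use a single infinite-dimensional such algebra $D$ for all $i$. Its weak closure $R$ is the hyperfinite $\mathrm{II}_1$ factor. Below, $\mathrm E_X$ denotes the trace preserving conditional expectation onto $X$. We check the two conditions of Proposition \ref{equiv}.

{\bf Step 1}: Small corners.
Let $N=R*L(\Z)$, and let $u$ be the generator of $\Z$. The algebras $u^iA_iu^{-i}$ generate a copy of $A$. By Lemma \ref{basic}(3), it is enough to treat the inclusion of the exact algebra $\mathrm C^*(D,u)$ in $N$.

Let $X\cong\Mat_k$ be a subfactor of $R$. We first show that $\mathrm C^*(X,u)\subseteq N$ is nuclear on small corners. Put $n=k^2+2$. Write $R=\Mat_k(R_1)$, and embed $R_1$ in the copy of $L(\F_2)$ given by the last two generators of $\F_n$. Continuous functions of the other generators give $k^2$ free semicircular elements. From these one forms, in the usual way, a semicircular element $s\in\Mat_k(\mathrm C^*_r(\F_n))$ which is free from $\Mat_k(L(\F_2))$ \cite{VDN}. A continuous function of $s$ is a Haar unitary. We obtain a trace preserving embedding $N\to\Mat_k(L(\F_n))$ which carries $\mathrm C^*(X,u)$ into $\Mat_k(\mathrm C^*_r(\F_n))$. The assertion follows from Theorem \ref{freegp} and Lemma \ref{basic}(3).

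Now let $\cF$ consist of $u$ and finitely many unitaries of a finite-dimensional unital subalgebra $D_0\subseteq D$, and let $\ep>0$. Since $R$ is hyperfinite and $D_0$ is finite dimensional, we may choose $X$ so that $\|\mathrm E_{D_0}\mathrm E_X(b)-b\|\le\ep$ for $b\in\cF\cap D_0$. The expectation of $N$ onto $X*L(\Z)$ restricts to a u.c.p.\ map $f\colon\mathrm C^*(D,u)\to\mathrm C^*(X,u)$, with $f(u)=u$ and $f|_D=\mathrm E_X|_D$. By the preceding paragraph, $f|_{\cF}$ is $(\dt,\ep)$-nuclear for some $\dt$. So is its composition with the automorphism $\Ad v*\id$ of $N$, for every unitary $v\in D_0'\cap R$. Since $(D_0'\cap R)'\cap R=D_0$, the weak* closed convex hull of these functions contains the function
\[
u\mapsto u,\qquad b\mapsto\mathrm E_{D_0}\mathrm E_X(b).
\]
By Lemma \ref{basic}(1), the inclusion of $\cF$ is $(\dt,2\ep)$-nuclear. Now apply Lemma \ref{gens}.

{\bf Step 2}: The weak expectation.
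There is a u.c.p.\ map $D\to A_i^{**}$ which is the identity on $A_i$ and preserves the trace. On the summand $M_{A_i}$ of $A_i^{**}$, use the expectation $R\to M_{A_i}$; on the complementary summand, use injectivity of $A_i^{**}$. Given a finite subset of $A_i$, choose a finite-dimensional unital $D_0\subseteq D$ which almost contains it. As in Lemma \ref{pull}, there are u.c.p.\ maps $\beta\colon D_0\to A_i$ with $\beta\mathrm E_{D_0}$ close to the identity on this set, and with $\tau\beta$ arbitrarily close to $\tau$. For small $\eta>0$, choose $\beta$ with $(1-\eta)\tau\beta\le\tau$, and replace it by $(1-\eta)\beta+(\tau-(1-\eta)\tau\beta)(\cdot)1$. We obtain normal trace preserving u.c.p.\ maps $\theta_i=\beta\mathrm E_{D_0}\colon M_{A_i}\to A_i$ of finite rank, which approximate the identity on $A_i$ in the point-norm topology.

For $0<r\le1$, let $\Theta_r\colon M_A\to M_A$ be the free product of the maps $r\theta_i+(1-r)\tau(\cdot)1$. It is normal and u.c.p.\ \cite{BD}. The projection $P_d$ onto the words of length $d\ge1$ has norm at most $4d$ \cite{RX}, and $\Theta_1P_d$ has finite-dimensional range in $A$. So, for $r<1$, the series $\Theta_r=\sum_d r^d\Theta_1P_d$ converges in norm, and $\Theta_r(M_A)\subseteq A$. As $r\to1$ and $\theta_i\to\id$, these maps converge to the identity on $A$. A point-weak* cluster point is a weak expectation.
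\end{proof}

To obtain algebras in $\cN$ one also needs strict comparison. By \cite{AGKP}, $\mathrm C^*_r(G)$ is simple, with a unique trace and strict comparison, if $G$ is finitely generated and acylindrically hyperbolic, has rapid decay, and has no non-trivial finite normal subgroup. This applies to all the groups below.

\begin{cor}\label{corFn}
Let $2\le n<\infty$. The algebra $\mathrm C^*_r(\F_n)$ is the only unital UCT algebra $A\in\cN$ with $M_A\cong L(\F_n)$ and $(\K_0(A),[1],\K_1(A))\cong(\Z,1,\Z^n)$. The natural homomorphism $\mathrm{Aut}(\mathrm C^*_r(\F_n))\to\mathrm{Out}(L(\F_n))\times\mathrm{GL}_n(\Z)$ is surjective.
\end{cor}

\begin{proof}
By Theorem \ref{freeprod} and \cite{AGKP}, $\mathrm C^*_r(\F_n)$ belongs to $\cN$ and satisfies the UCT. Its K-theory is as stated, by the theorem of Pimsner and Voiculescu. Apply Theorem \ref{main}.
\end{proof}

\begin{cor}\label{corfp}
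The pair $(M_A,\mathrm{Ell}(A))$ is a complete invariant on the union of the following two classes:
\begin{enumerate}
\item the infinite-dimensional reduced free products of Theorem \ref{freeprod} which are simple and have a unique trace and strict comparison;
\item the algebras $\mathrm C^*_r(G)$, where $G$ is finitely generated, virtually free, not virtually cyclic, and has no non-trivial finite normal subgroup.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), use Theorems \ref{freeprod} and \ref{main}. For (2), let $\F_n\subseteq G$ have finite index $k$. Then $\mathrm C^*_r(G)$ is the range of a trace preserving conditional expectation on $\mathrm C(G/\F_n)\rtimes_rG\cong\Mat_k(\mathrm C^*_r(\F_n))$. So it is exact, and it has (N) by Proposition \ref{equiv}. It satisfies the UCT by \cite{Tu}, since $G$ has the Haagerup property.
\end{proof}

For example,
\[
\mathrm C^*_r(\Z^3*\Z*\Z)\cong\mathrm C^*_r(\Z^2*\Z^2*\Z^2).
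\]
Both algebras generate $L(\F_3)$ \cite{Dy}, and both have $\K_0=\Z[1]\oplus\Z^3$, with the trace vanishing on $\Z^3$, and $\K_1=\Z^6$ \cite{FG}.

\end{document}
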